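\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\renewcommand{\a}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\hpi}{\frac{\pi}{2}}
\newcommand{\p}{\partial}
\newcommand{\dd}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\lo}{\underline{u}}
\newcommand{\up}{\overline{u}}
\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\Im}{\mathrm{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\hat}{\widehat}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
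\theoremstyle{remark}
\newtheorem{rk}[prop]{Remark}

\title[Partial regularity of dHYM metrics]{Partial regularity of deformed Hermitian Yang-Mills metrics on K\"ahler threefolds in all phases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C55; Secondary 35B65, 35D40, 32W20}
\keywords{deformed Hermitian Yang-Mills metric, subcritical phase, viscosity solution, partial regularity}

\begin{document}
\begin{abstract}
We prove that every continuous viscosity solution of the deformed Hermitian Yang-Mills equation on a K\"ahler threefold is smooth outside a closed set of measure zero, and that its curvature is a measure. There is no restriction on the phase. In the subcritical range, where the equation has no concavity and singular solutions exist, we also show that solutions are almost calibrated in the sense of currents. On a compact threefold this bounds the mass of the curvature and the volume of the regular part by an intersection number. In arbitrary dimension and phase, we prove partial regularity for all solutions of locally finite volume.
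\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be an $n$-dimensional complex manifold, not necessarily compact, carrying a K\"ahler form $\a$ and a smooth closed real $(1,1)$-form $\hat{\chi}$. For a function $\phi$ put $\chi_\phi:=\hat{\chi}+\dd\phi$, and let $\lambda_1\geq\dots\geq\lambda_n$ be the eigenvalues of $\chi_\phi$ with respect to $\a$. The {\it deformed Hermitian Yang-Mills} (dHYM) equation with phase $c\in(-n\hpi,n\hpi)$ is
\begin{equation}\label{dHYM}
\Theta(\chi_\phi):=\sum_{i=1}^n\arctan\lambda_i=c.
\end{equation}
Since
\[
(\a+\sqrt{-1}\chi_\phi)^n=v_\phi\, e^{\sqrt{-1}\Theta(\chi_\phi)}\a^n,\qquad v_\phi:=\prod_{i=1}^n\sqrt{1+\lambda_i^2},
\]
this is one branch of the equation $\Im\big(e^{-\sqrt{-1}c}(\a+\sqrt{-1}\chi_\phi)^n\big)=0$ of \cite{MMMS00,LYZ01,JY17}, the mirror of the special Lagrangian equation. The integral of $v_\phi\a^n$ is the {\it volume} of $\phi$. The phase is called {\it supercritical}, {\it critical} or {\it subcritical} according as $|c|$ is greater than, equal to or less than $(n-2)\hpi$.

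The analysis of \eqref{dHYM} has relied on hidden concavity. Yuan \cite{Yua06} showed that the level set $\{\Theta=c\}$ bounds a convex set exactly when $|c|\geq(n-2)\hpi$. Collins-Picard-Wu \cite{CPW17} and Takahashi \cite{Tak20} found concave functions of $\Theta$ in the supercritical range and in the highest branch, respectively. Convexity of the level set underlies the existence theorems of Collins-Jacob-Yau \cite{CJY20} and Chen \cite{Che21}, and their extension to the critical phase by Fu-Yau-Zhang \cite{FYZ25}. In the subcritical range no function of $\Theta$ is concave or convex. This range first appears on threefolds, the case of main interest in mirror symmetry, where it is the interval $|c|<\hpi$.

Our starting point is that on a threefold some convexity survives at a distance from the equation. The {\it almost calibrated} region $\{|\Theta|<\hpi\}$ contains every subcritical level set, and its complement is the union of two convex sets. Moreover, it is the region where the form
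\[
\mu_\phi:=\Re(\a+\sqrt{-1}\chi_\phi)^3=\a^3-3\a\wedge\chi_\phi^2
\]
is positive. This form is only quadratic in $\phi$, and it makes sense as a current for $\phi\in W^{1,2}_{\rm loc}$. The first main theorem converts viscosity inequalities for the phase into an inequality between currents.

\begin{thm}\label{mass}
Let $n=3$ and $0\leq c_0<\hpi$. Suppose that $\phi\in C^0(X)$ satisfies $-c_0\leq\Theta(\chi_\phi)\leq c_0$ in the viscosity sense. Then $\phi\in W^{1,2}_{\rm loc}$, the current $\chi_\phi$ has measure coefficients, and $\mu_\phi$ is a positive measure with
\begin{equation}\label{massineq}
|\chi_\phi|_\a\,\a^3\leq\frac{48}{\hpi-c_0}\,\mu_\phi.
\end{equation}
Locally, $\phi$ is the limit, uniformly and in $W^{1,2}$, of $C^{1,1}$ potentials with $|\Theta|<\hpi$ almost everywhere.
\end{thm}

Before stating the second main theorem, let us recall what is known about weak solutions. They exist in every phase.

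\begin{thm}[Harvey-Lawson \cite{HL09,HL20}]\label{HL}
Let $\Omega\subset\C^n$ be a bounded strictly convex domain with smooth boundary, let $\a$ be the Euclidean metric and $\hat{\chi}=0$. For every $c\in(-n\hpi,n\hpi)$ and every $g\in C^0(\p\Omega)$, equation \eqref{dHYM} has a unique viscosity solution $\phi\in C^0(\overline{\Omega})$ with $\phi=g$ on $\p\Omega$.
\end{thm}

Subcritical solutions can be singular. A solution $U$ of the real special Lagrangian equation gives the solution $4U(\Re\, z)$ of \eqref{dHYM}. So the examples of Nadirashvili-Vl\u{a}du\c{t} \cite{NV10}, Wang-Yuan \cite{WY13} and Mooney-Savin \cite{MS24} all occur on threefolds, and in the last of these the gradient jumps across a hypersurface. Fan-Li-Wang \cite{FLW26} showed that interior H\"older estimates fail even for smooth solutions. The closest positive results in the literature concern the real equation and assume a bound on the Hessian. Fan \cite{Fan26} treats semiconvex $W^{2,1}$ solutions in dimension three, and Bhattacharya-Orriols-Skorobogatova \cite{BOS26} obtain sharp partial regularity for $C^{1,1}$ solutions. To our knowledge, it was not known whether a continuous subcritical solution of \eqref{dHYM} on a K\"ahler threefold must be smooth near even one point.

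\begin{thm}\label{main}
Let $n=3$, let $c\in(-\frac{3\pi}{2},\frac{3\pi}{2})$ be arbitrary, and let $\phi\in C^0(X)$ be a viscosity solution of \eqref{dHYM}. Then:
\begin{enumerate}
\item The current $\chi_\phi$ has measure coefficients.
\item There is a closed set $\Sigma\subset X$ of Lebesgue measure zero such that $\phi$ is smooth on $X\setminus\Sigma$.
\item If $X$ is compact and $|c|<\hpi$, then the number $Z:=\int_X(\a+\sqrt{-1}\hat{\chi})^3$ has positive real part, and
\[
\int_X|\chi_\phi|_\a\,\a^3\leq\frac{48\,\Re\, Z}{\hpi-|c|},\qquad
\int_{X\setminus\Sigma}v_\phi\,\a^3\leq\frac{\Re\, Z}{\cos c}.
\]
\end{enumerate}
\end{thm}

\begin{cor}
For $n=3$, every solution given by Theorem \ref{HL} is smooth on an open dense subset of $\Omega$ of full measure.
\end{cor}

Only the bound on the curvature uses the dimension. We say that $\phi\in C^0(X)$ has {\it locally finite volume} if near each point it is a uniform limit of smooth potentials of bounded volume.

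\begin{thm}\label{alldim}
Let $n$ and $c$ be arbitrary, and let $\phi\in C^0(X)$ be a viscosity solution of \eqref{dHYM}. Suppose that $\phi$ has locally finite volume, or that locally $\chi_\phi\geq-C\a$ or $\chi_\phi\leq C\a$. Then $\phi$ is smooth outside a closed set of measure zero.
\end{thm}

A few remarks on these statements are in order.
\begin{itemize}
\item By the example of \cite{MS24}, the set $\Sigma$ can have real codimension one, and the measure $\chi_\phi$ can have a non-zero singular part. Solutions need not be H\"older continuous either. To see this, add a multiple of $|z_3|^2$ to the singular solution of the complex Monge-Amp\`ere equation in two variables found by Wang-Wang \cite{WW24}.
\item The volume decreases along the line bundle mean curvature flow \cite{JY17} and along the tangent Lagrangian phase flow \cite{Tak20}. So Theorem \ref{alldim} applies to any viscosity solution that is a uniform limit of a smooth trajectory of either flow, up to additive constants. The one-sided bound in Theorem \ref{alldim} holds automatically for supercritical phases.
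\item We do not prove that solutions exist on a compact manifold. For $n\geq4$, we do not know whether the extra hypothesis in Theorem \ref{alldim} can be dropped (see Remark \ref{whythree}).
\end{itemize}

As in \cite{ASS12,SY25}, the last step of the proof is Savin's small perturbation theorem \cite{Sav07}, which applies wherever the solution is twice differentiable. The difficulty is to find such points. A bound on $\dd\phi$ as a measure gives a second order expansion only in the $L^1$ sense. Even a continuous plurisubharmonic function can have thin deep wells along complex hypersurfaces, at arbitrarily small scales near almost every point, and $L^1$ estimates do not see them. We rule such wells out in two steps. A count of Monge-Amp\`ere mass shows that $\phi$ agrees with a quasi-plurisubharmonic minorant on a large set. From that minorant we then build smooth test functions which dip below the wells and touch $\phi$ between them.

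Section \ref{fnd} fixes notation and states the results we quote. Theorem \ref{mass} is proved in Section \ref{approx}. The minorants are constructed in Section \ref{minor}. In Section \ref{partial} we construct the test functions and prove Theorems \ref{main} and \ref{alldim}.

\section{Foundations}\label{fnd}
\subsection{Notations and formulas}
Apart from Theorem \ref{main} (3), all our statements are local. We work in a coordinate domain $\Omega\subset\C^n$, write $\hat{\chi}=\dd\rho$, and put $u:=\rho+\phi$. We denote the complex Hessian $(u_{j\bar{k}})$ by $Hu$, Lebesgue measure by $dV$, and the measure of a set $E$ by $|E|$. The norm of a matrix is the Hilbert-Schmidt norm. For a Hermitian matrix $A$, let $\Theta_x(A)$ be its phase with respect to $\a(x)$. Then \eqref{dHYM} reads
\begin{equation}\label{local}
\Theta_x(Hu)=c.
\end{equation}

A $C^2$ function $q$ {\it touches $u$ from below} (resp. {\it above}) at $x$ if $u-q$ has a local minimum (resp. maximum) at $x$. The inequality $\Theta_x(Hu)\leq c$ holds in the viscosity sense if $\Theta_x(Hq(x))\leq c$ whenever $q$ touches $u$ from below at $x$. The opposite inequality is defined using functions that touch from above. We refer to \cite{CIL92,CC95} for the standard theory. Note that $-u$ solves \eqref{local} with phase $-c$.

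The function $\Theta_x$ is increasing in $A$, and for $s\geq0$
\begin{equation}\label{shift}
\Theta_x(A+s\a(x))\leq\Theta_x(A)+ns.
\end{equation}
Its dependence on the metric is uniform in $A$:
\begin{equation}\label{freeze}
e^{-s}\a(x)\leq\a(y)\leq e^s\a(x)\quad\Longrightarrow\quad|\Theta_x(A)-\Theta_y(A)|\leq ns.
\end{equation}
Indeed, by the min-max formula each eigenvalue is multiplied by a factor in $[e^{-s},e^s]$, and $|\frac{d}{ds}\arctan(e^s\lambda)|\leq1$.

We write $u_\e(x):=\inf_y\big(u(y)+\e^{-1}|x-y|^2\big)$ and $u^\e:=-(-u)_\e$. The function $u_\e\leq u$ is semiconcave, the function $u^\e\geq u$ is semiconvex, and both converge to $u$ locally uniformly. If $q$ touches $u_\e$ from below at $x$, then a translate of $q$ touches $u$ from below at a point $y$, and $|x-y|\to0$ locally uniformly as $\e\to0$. By \eqref{freeze}, the inequality $\Theta_x(Hu)\leq c$ therefore implies $\Theta_x(Hu_\e)\leq c+o(1)$ on compact subsets. The symmetric statement holds for $u^\e$.

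\subsection{Envelopes}
For a continuous plurisubharmonic (psh) function $v$, let $\MA(v)$ be its Monge-Amp\`ere measure, normalized to equal $\det(Hv)\,dV$ when $v\in C^{1,1}$. It is weakly continuous under locally uniform convergence \cite{BT76}.

Let $F=C|z|^2+f$, where $C>0$ and $f$ is bounded and uniformly continuous on $\C^n$. We set
\[
\cP F:=\sup\{v\mid v\text{ is psh on }\C^n,\ v\leq F\}.
\]
The following facts are standard (cf.\ \cite{BT82,Ber09}).

\begin{lem}\label{env}
\begin{enumerate}
\item $\cP F$ is continuous and psh, and $\sup|\cP F-\cP F'|\leq\sup|F-F'|$. In particular $\big|\cP F-C|z|^2\big|\leq\sup|f|$.
\item $\MA(\cP F)$ is carried by the contact set $\{\cP F=F\}$.
\item If $F$ is semiconcave, then $\cP F\in C^{1,1}_{\rm loc}$. If $f$ is smooth with compact support, then $\MA(\cP F)=\mathbf{1}_{\{\cP F=F\}}\det(HF)\,dV$.
\end{enumerate}
\end{lem}
\begin{proof}
The upper regularization of $\cP F$ is psh and at most $F$, so $\cP F$ is psh. The inequalities in (1) are clear. Suppose that $F(z+h)+F(z-h)-2F(z)\leq2K|h|^2$. Then
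\[
\tfrac12\big(\cP F(z+h)+\cP F(z-h)\big)-K|h|^2
\]
is psh and at most $F$, hence at most $\cP F$. So $\cP F$ is semiconcave and subharmonic, and is therefore $C^{1,1}_{\rm loc}$. Approximating $f$ by $f_\e$ gives continuity in general. Statement (2) is the balayage property of \cite{BT82}. Finally, two $C^{1,1}$ functions have the same Hessian almost everywhere on the set where they agree.
\end{proof}

\subsection{Two regularity theorems}
\begin{thm}[Alberti-Bianchini-Crippa \cite{ABC14}]\label{taylor}
Let $f\in L^1_{\rm loc}$ be a function whose Laplacian is a locally finite signed measure. Then for almost every $x$ there is a real polynomial $Q$ of degree at most two such that
\[
r^{-2}(f-Q)(x+r\,\cdot\,)\to0\quad\text{in }L^1_{\rm loc}\text{ as }r\to0.
\]
\end{thm}
This follows by applying \cite[Theorem 3.4]{ABC14} to the gradient of the Newtonian potential and integrating. We call $Q$ the {\it Taylor polynomial} of $f$ at $x$.

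\begin{thm}[Savin \cite{Sav07}]\label{savin}
Let $F(M,z)$ be a $C^2$ function of a real symmetric matrix $M$ and a point $z$ of a ball $B_R$. Suppose that $F$ is non-decreasing in $M$, that $F(0,z)=0$, and that for $|M|\leq1$ we have $K^{-1}I\leq D_MF\leq KI$ and $\|F\|_{C^2}\leq K$. There is $\delta>0$, depending only on $K$, $R$ and the dimension, such that every continuous viscosity solution of $F(D^2w,z)=0$ with $|w|\leq\delta$ is $C^{2,\beta}$ in $B_{R/2}$ for some $\beta>0$.
\end{thm}

\section{Almost calibrated approximation}\label{approx}
In this section $n=3$, and traces, norms and the elementary symmetric function $\s_2$ are taken with respect to $\a(x)$. For a Hermitian matrix $A$ with trace-free part $A^\circ$, set
\[
t(A):=\tr_\a A,\qquad N(A):=\sqrt{3+\tfrac32|A^\circ|^2}.
\]
Since $\s_2(A)=\frac13t^2-\frac12|A^\circ|^2$, we have
\begin{equation}\label{lorentz}
1-\s_2(A)=\tfrac13\big(N-|t|\big)\big(N+|t|\big),\qquad|A|\leq N+|t|.
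\end{equation}

\begin{lem}\label{alg}
The function $N$ is convex, and $t+N$ and $t-N$ are non-decreasing in $A$. If $\Theta_x(A)<\hpi-\kappa$ with $\kappa\geq0$, then $t-N<-\kappa$. If $\Theta_x(A)>-\hpi+\kappa$, then $t+N>\kappa$. If $|t|<N$, then $|\Theta_x(A)|<\hpi$.
\end{lem}
\begin{proof}
Convexity is clear. For $B\geq0$ we have $|B^\circ|^2\leq\frac23t(B)^2$, so $|N(A+B)-N(A)|\leq t(B)$. This gives the monotonicity.

The number $1-\s_2$ is a positive multiple of $\cos\Theta_x$, so the last statement follows from \eqref{lorentz}. The set $\{t\geq N\}$ is convex, it contains $\a(x)$, and $\cos\Theta_x\leq0$ on it. Hence $\Theta_x\geq\hpi$ on this set. If $\Theta_x(A)<\hpi-\kappa$, then $A+\frac{\kappa}{3}\a(x)$ lies outside it by \eqref{shift}, which says that $t(A)+\kappa<N(A)$. For the remaining statement, replace $A$ by $-A$.
\end{proof}

The next lemma is a double regularization in the spirit of Lasry-Lions \cite{LL86}, with the second convolution replaced by an obstacle problem. The $C^{1,1}$ estimate in its proof is the usual one for fully non-linear obstacle problems (cf.\ \cite{Lee98}).

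\begin{lem}\label{obstacle}
Let $B\Subset\Omega$ be a ball, $0<b\leq1$, and let $\lo\leq\up$ be continuous on $\overline{B}$. Suppose that $\lo$ is semiconvex, that $\up$ is semiconcave, and that in the viscosity sense
\[
(t+N)(H\lo)\geq2b,\qquad(t-N)(H\up)\leq-b.
\]
Then there is $w\in C^{1,1}_{\rm loc}(B)$ with $\lo\leq w\leq\up$ and $(N-|t|)(Hw)\geq b$ almost everywhere.
\end{lem}
\begin{proof}
Since $\lo$ is semiconvex, we can choose $\delta>0$ such that $\delta\,t(Hq)\geq-b$ wherever a function $q$ touches $\lo$ from above. Set
\[
G(x,A):=(1+\delta)t(A)+N(A)-b.
\]
As a function of the real Hessian, $G$ is convex and uniformly elliptic, and it depends smoothly on $x$. We have $G(x,H\lo)\geq0$ in the viscosity sense.

For $k\geq1$, Perron's method gives a solution of
\[
G(x,Hw_k)=k\,(w_k-\up)_+\ \text{ in }B,\qquad w_k=\lo\ \text{ on }\p B.
\]
It lies between $\lo$ and the solution of $G=0$ with the same boundary values. Suppose that $w_k-\up$ has a positive maximum, necessarily at an interior point. A paraboloid of fixed opening touches $\up$ from above there, and so it also touches $w_k$ from above. Hence $0\leq k(w_k-\up)_+\leq C_0$, with $C_0$ independent of $k$.

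By Caffarelli's estimate \cite[Theorem 7.1]{CC95}, the $w_k$ are bounded in $W^{2,p}_{\rm loc}(B)$ for every $p<\infty$. A subsequence converges locally uniformly to some $w\in W^{2,p}_{\rm loc}(B)$ with $\lo\leq w\leq\up$ and, in the viscosity sense,
\begin{equation}\label{obs}
0\leq G(x,Hw)\leq C_0\ \text{ in }B,\qquad G(x,Hw)=0\ \text{ in }\{w<\up\}.
\end{equation}

Let $x$ be a point of the contact set $\{w=\up\}$, and let $q\geq\up$ be a paraboloid of fixed opening with $q(x)=\up(x)$. The Harnack inequality \cite[Theorem 4.3]{CC95}, applied to $q-w\geq0$, gives $q-w\leq C|\cdot-x|^2$ near $x$, locally uniformly in $x$. Now let $y$ be a point at a small distance $d>0$ from the contact set. By what we have just shown, $w$ differs from an affine function by $O(d^2)$ on $B_d(y)$. So the Evans-Krylov-Caffarelli estimate \cite[Theorem 8.1]{CC95} bounds $D^2w(y)$ independently of $d$. The same quadratic bound controls $D^2w$ almost everywhere on the contact set. Thus $w\in C^{1,1}_{\rm loc}(B)$.

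Finally, consider a point where $w$ is twice differentiable. If $t(Hw)<0$, then $G\geq0$ gives $N-|t|=N+t\geq b-\delta t\geq b$. If $t(Hw)\geq0$, then $G\geq\sqrt3-b>0$, so the point lies in the contact set by \eqref{obs}. There $w$ touches $\up$ from below to second order, and therefore $N-|t|=N-t\geq b$.
\end{proof}

For $u\in W^{1,2}_{\rm loc}$ and $\zeta\in C_c^\infty$, we define
\begin{equation}\label{square}
\int\zeta\,\a\wedge(\dd u)^2:=-\int\sqrt{-1}\,\p u\wedge\bar{\p}u\wedge\dd\zeta\wedge\a.
\end{equation}
Since $d\a=0$, this agrees with the pointwise definition when $u\in C^{1,1}$, and it is continuous under convergence in $W^{1,2}_{\rm loc}$. So $\mu_\phi$ is well defined for $\phi\in W^{1,2}_{\rm loc}(X)$. If $X$ is compact, smooth approximation shows that its integral is $\Re\, Z$.

No gradient estimate is available, so we cannot use \eqref{square} with a cut-off function to bound the mass. Instead we arrange that all the approximations agree near the boundary.

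\begin{proof}[Proof of Theorem \ref{mass}]
Fix concentric balls $B'\Subset B\Subset B''\Subset\Omega$, and put $\kappa:=\frac12(\hpi-c_0)$. For small $\e$, Lemma \ref{alg} shows that on $B''$
\begin{equation}\label{conv}
(t+N)(Hu^\e)\geq\kappa,\qquad(t-N)(Hu_\e)\leq-\kappa
\end{equation}
in the viscosity sense. Let $\omega_\e:=\sup_{B''}(u^\e-u_\e)$. Then $\omega_\e\to0$, and
\[
u-\omega_\e\leq u^\e-\omega_\e\leq u_\e\leq u.
\]
Choose $\zeta\in C_c^\infty(B)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B'$. Choose $\eta>0$ so small that adding $\pm3\eta H\zeta$ to a matrix changes $t\pm N$ by at most $\kappa/4$.

\smallskip
\noindent{\bf Step 1 (one approximation).} Fix a small $\e_0$ with $\omega_{\e_0}\leq\eta$. Apply Lemma \ref{obstacle} on $B''$ to the pair $u^{\e_0}-\omega_{\e_0}\leq u_{\e_0}$, with $b=\kappa/2$. We get $w_0\in C^{1,1}(\overline{B})$ with $|w_0-u|\leq\eta$ and $(N-|t|)(Hw_0)\geq\kappa/2$ almost everywhere. As $w_0$ is $C^{1,1}$, the inequalities $t+N\geq\kappa/2$ and $t-N\leq-\kappa/2$ also hold for $Hw_0$ in the viscosity sense, by Jensen's lemma.

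\smallskip
\noindent{\bf Step 2 (gluing).} For small $\e$ with $\omega_\e\leq\eta$, define on $\overline{B}$
\begin{align*}
\lo&:=\max\{u^\e-\omega_\e-3\eta(1-\zeta),\ w_0-3\eta\zeta\},\\
\up&:=\min\{u_\e+3\eta(1-\zeta),\ w_0+3\eta\zeta\}.
\end{align*}
Both $u^\e-\omega_\e$ and $u_\e$ differ from $w_0$ by at most $2\eta$. It follows that $\lo\leq\up$, and that $\lo=\up=w_0$ wherever $\zeta=0$. On $B'$ we have $u-\omega_\e\leq\lo\leq\up\leq u$.

The function $\lo$ is semiconvex. It is a maximum of two subsolutions, so it satisfies $(t+N)(H\lo)\geq\kappa/4$ by \eqref{conv} and the choice of $\eta$. Likewise $\up$ is semiconcave and satisfies $(t-N)(H\up)\leq-\kappa/4$. Lemma \ref{obstacle} with $b=\kappa/8$ now gives $w_\e\in C^{1,1}(\overline{B})$ with
\[
w_\e=w_0\ \text{ off }\supp\zeta,\qquad|w_\e-u|\leq\omega_\e\ \text{ on }B',\qquad(N-|t|)(Hw_\e)\geq\kappa/8\ \text{ a.e.}
\]
By Lemma \ref{alg} we have $|\Theta_x(Hw_\e)|<\hpi$ almost everywhere, and by \eqref{lorentz}
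\begin{equation}\label{ptwise}
|Hw_\e|\leq\frac{24}{\kappa}\big(1-\s_2(Hw_\e)\big).
\end{equation}

\smallskip
\noindent{\bf Step 3 (the limit).} We have $\s_2(Hw)\a^3=3\a\wedge(\dd w)^2$, and $\a$ is closed. Stokes' theorem therefore gives
\[
\int_B\big(1-\s_2(Hw_\e)\big)\a^3=\int_B\big(1-\s_2(Hw_0)\big)\a^3.
\]
So $Hw_\e$ is bounded in $L^1(B)$ independently of $\e$, and $Hu$ is a measure on $B'$. For $w:=w_\e-w_{\e'}$ and $\xi\in C_c^\infty(B')$,
\[
\int\xi^2|\nabla w|^2=-\int\xi^2w\,\Delta w+\frac12\int w^2\Delta(\xi^2),
\]
and this tends to zero as $\e,\e'\to0$. Thus $w_\e\to u$ in $W^{1,2}_{\rm loc}(B')$, and $(1-\s_2(Hw_\e))\a^3\to\mu_\phi$ as currents. Letting $\e\to0$ in \eqref{ptwise} and using lower semicontinuity of the total variation, we obtain \eqref{massineq}.
\end{proof}

\begin{rk}\label{whythree}
The obstacle problem is used to keep the Hessian out of a convex set. For $n=3$, two convex sets exhaust the region where $\Re(\a+\sqrt{-1}\chi)^n\leq0$. For $n\geq4$, the complement of an almost calibrated region around a subcritical phase has a non-convex component, and the argument does not apply as it stands.
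\end{rk}

\section{Quasi-plurisubharmonic minorants}\label{minor}
In this section $n$ is arbitrary, and the eigenvalues $\lambda_1\geq\dots\geq\lambda_n$ and traces are taken with respect to the Euclidean metric.

\begin{dfn}
A function $u\in C^0(\Omega)$ has {\rm enough minorants} if there are countably many balls $B_k\subset\Omega$, constants $C_k$ and continuous functions $P_k\leq u$ on $B_k$, such that each $P_k+C_k|z|^2$ is psh and the sets $\{P_k=u\}$ cover almost all of $\Omega$.
\end{dfn}

\begin{prop}\label{enough}
Let $u\in C^0(\Omega)$ be a function whose Laplacian is a locally finite measure. Each of the following conditions implies that $u$ has enough minorants.
\begin{enumerate}
\item[(a)] $Hu\geq-CI$ for some constant $C$.
\item[(b)] $\tr Hu\leq C$ for some constant $C$.
\item[(c)] There is $K$ with the following property. If $C\geq1$ and $q$ touches $u$ from below at $x$ with $Hq(x)\geq-CI$, then $\lambda_2(Hq(x))\leq KC$.
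\item[(d)] $u$ has locally finite volume.
\end{enumerate}
\end{prop}
\begin{proof}
In case (a) we take $P=u$.

In case (b), let $Q$ be the Taylor polynomial of $u$ at a point $x$. The mean value inequality gives $u\geq Q-o(|\cdot-x|^2)$ near $x$, with equality at $x$. So almost every point $x$ lies, for some integer $M$, in the set $E_M$ of points with the following property: there is a paraboloid $q_x$ of opening $-M$, with $|\nabla q_x(x)|\leq M$, such that $q_x(x)=u(x)$ and $q_x\leq u$ on $B_{1/M}(x)$. On a ball $B$ of diameter less than $1/M$, the function $\sup\{q_x\mid x\in E_M\cap B\}$ is a semiconvex minorant that equals $u$ on $E_M\cap B$.

We treat (c) and (d) together. Let $B\Subset\Omega$ be a small ball, and let $\xi$ be a smooth cut-off function equal to $1$ near $\overline{B}$ and supported in a slightly larger ball. For $C\geq1$ put
\[
F:=\xi u+C|z|^2,\qquad P:=\cP F,\qquad\cC:=\{P=F\}\cap B.
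\]
We claim that there are a constant $K_1$, independent of $B$ and $C$, and a finite measure $\nu$ on $B$, independent of $C$, such that
\begin{equation}\label{count}
\MA(P)\leq K_1C^n\,dV+C^{n-1}\nu\quad\text{on }\cC.
\end{equation}

Assume this for the moment. By Lemma \ref{env} (1), $C^{-1}P\to|z|^2$ uniformly as $C\to\infty$, so $\liminf C^{-n}\MA(P)(B)\geq|B|$. Since $\MA(P)|_B$ is carried by $\cC$, it follows from \eqref{count} that $|\cC|\geq|B|/2K_1$ for large $C$. The function $P-C|z|^2$ is a minorant of $u$ on $B$ with contact set $\cC$. Now let $B$ run through all small rational balls. The union of the contact sets fills a fixed fraction of each of these balls. So its complement has no density point and has measure zero.

\smallskip
\noindent{\bf Proof of \eqref{count} in case (d).} Let $w_j\to u$ uniformly on $\supp\xi$, with $w_j$ smooth and $v_j:=\prod_i(1+\lambda_i(Hw_j)^2)^{1/2}$ bounded in $L^1$. By Lemma \ref{env} (3), on $B$ we have
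\[
\MA\big(\cP(\xi w_j+C|z|^2)\big)\leq\prod_i\big(C+|\lambda_i(Hw_j)|\big)\,dV\leq\big(C^n+2^nC^{n-1}v_j\big)\,dV.
\]
Let $j\to\infty$ along a subsequence, and take for $\nu$ the weak limit of $2^nv_j\,dV$.

\smallskip
\noindent{\bf Proof of \eqref{count} in case (c).} Put $P_\e:=\cP\big((\xi u)_\e+C|z|^2\big)$. This function is $C^{1,1}_{\rm loc}$, and $P_\e\to P$ uniformly. Off its contact set, $\det HP_\e=0$ almost everywhere.

At almost every contact point in $B$, the function $P_\e-C|z|^2$ touches $(\xi u)_\e$ from below to second order, and its complex Hessian is at least $-CI$. For small $\e$, we can translate this test function to a nearby point where it touches $u$. Then (c) gives $\lambda_2(HP_\e)\leq(K+1)C$. Consequently $\det HP_\e\leq((K+1)C)^{n-1}\tr HP_\e$ almost everywhere in $B$. Letting $\e\to0$, we get the inequality of measures
\begin{equation}\label{MAtr}
\MA(P)\leq((K+1)C)^{n-1}\tr HP\quad\text{on }B.
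\end{equation}

The function $f:=F-P$ is continuous and non-negative, and $m:=\tr Hf$ is a signed measure on $B$. We show that $m\geq0$ on $\cC=\{f=0\}$. Let $x\in\cC$. If $m(B_s(x))<0$ for all small $s$, then the spherical means of $f$ around $x$ decrease strictly from $f(x)=0$, which is impossible. So $m(B_{s_j}(x))\geq0$ for some sequence $s_j\to0$. By the Besicovitch differentiation theorem, $dm/d|m|=1$ at $|m|$-almost every point of $\cC$.

Hence $\tr HP\leq\tr HF\leq nC\,dV+|\tr Hu|$ on $\cC$. Together with \eqref{MAtr}, this proves \eqref{count}.
\end{proof}

\section{Partial regularity}\label{partial}
The aim of this section is the following criterion, valid in any dimension and phase.

\begin{thm}\label{criterion}
Let $u\in C^0(\Omega)$ be a viscosity solution of \eqref{local} whose Laplacian is a locally finite measure. If both $u$ and $-u$ have enough minorants, then $u$ is smooth outside a closed set of measure zero.
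\end{thm}

\subsection{Test functions}
The equation plays no role in the next lemma. It says that a function with a good minorant can be touched from below, stably, by a smooth and almost psh function. The point of contact need not be a global minimum, and the open set $U$ is chosen to exclude the wells.

\begin{lem}\label{touch}
Let $p_k\leq f_k$ be continuous functions on $B_3\subset\C^n$. Suppose that $Hp_k\geq-C_1I$, that $f_k\to0$ and $p_k\to0$ in $L^1(B_3)$, and that the total variation of the measure $Hp_k$ on $B_3$ tends to zero. Then for every $\eta>0$ there is $\gamma>0$ with the following property. For all large $k$, there are a non-empty open set $U\subset B_1$ and a smooth function $v$ on $\C^n$ such that
\begin{equation}\label{gap}
Hv\geq-2\eta I,\qquad\min_{\overline{U}}(f_k-v)\leq\min_{\p U}(f_k-v)-\gamma.
\end{equation}
\end{lem}
\begin{proof}
By the continuity of $\MA$, there is $\e_0\in(0,\frac1{10}]$ such that every continuous psh function within $4\e_0$ of $|z|^2$ on $B_1$ has Monge-Amp\`ere mass at least $\frac12|B_{1/2}|$ on $B_{1/2}$. Put $\e:=\e_0\eta$.

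We mollify $p_k$ at a sufficiently small scale and subtract a constant that tends to zero. In this way we may assume that $p_k$ is smooth and that the hypotheses hold on $B_2$. By the mean value inequality, $p_k\leq\e/10$ on $B_2$ for large $k$.

Choose a smooth convex function $\theta$ with $0\leq\theta'\leq1$, $\theta\geq-2\e$, and $\theta(s)=s$ for $s\geq-\e$. Put $g_k:=\theta(p_k)$. Then
\[
|g_k|\leq2\e,\qquad g_k\to0\ \text{ in }L^1(B_2),\qquad Hg_k\geq\theta'(p_k)Hp_k.
\]
In particular, every eigenvalue of $Hg_k$ is at least $-C_1$ and at least $-|Hp_k|$.

\smallskip
\noindent{\bf Step 1 (minors).} Let $m_j$ be the $j$-th elementary symmetric function of the absolute values of the eigenvalues of $Hg_k$. We show by induction that
\begin{equation}\label{minors}
m_j\to0\ \text{ in }L^1_{\rm loc}(B_2)\text{ as }k\to\infty,\qquad j=1,\dots,n.
\end{equation}
Let $0\leq\zeta\in C_c^\infty(B_2)$. For $j=1$, we have $m_1\leq\tr Hg_k+2n|Hp_k|$, and $\int\zeta\tr Hg_k=\int g_k\tr H\zeta\to0$.

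Let $j\geq2$. A product of $j$ eigenvalues differs from its absolute value only if one of the factors lies in $[-C_1,0)$. Therefore
\[
m_j\leq\s_j(Hg_k)+2nC_1m_{j-1}.
\]
With $\beta:=\dd|z|^2$, the integral $\int\zeta\,\s_j(Hg_k)\,dV$ is a constant multiple of
\[
\int g_k\,\dd\zeta\wedge(\dd g_k)^{j-1}\wedge\beta^{n-j}.
\]
This is at most $C(\zeta)\,\e\int_{\supp\zeta}m_{j-1}$ in absolute value, and \eqref{minors} follows.

\smallskip
\noindent{\bf Step 2 (a good contact point).} Let $\xi\in C_c^\infty(B_2)$ satisfy $0\leq\xi\leq1$ and $\xi=1$ on $B_1$. Put
\[
F:=2\xi g_k+\eta|z|^2,\qquad W:=\cP F.
\]
Then $\big|W-\eta|z|^2\big|\leq4\e_0\eta$, so $\MA(W)(B_{1/2})\geq\frac12\eta^n|B_{1/2}|$. On the other hand, Lemma \ref{env} (3) gives on $B_1$
\[
\MA(W)\leq\Big(\eta^n\mathbf{1}_{\{W=F\}}+C(\eta)\sum_{j=1}^nm_j\Big)dV.
\]
By \eqref{minors}, the set $\{W=F\}\cap B_{1/2}$ has measure at least $\frac12|B_{1/2}|-o(1)$. Since $f_k$ and $p_k$ tend to zero in measure, for large $k$ this set contains a point $y$ with $|f_k(y)|\leq\e/10$ and $|p_k(y)|\leq\e/10$.

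\smallskip
\noindent{\bf Step 3 (the test function).} Set
\[
v_0:=W-\eta|z|^2-\eta|z-y|^2,\qquad U:=\{z\in B_1\mid p_k(z)>-\e\}.
\]
Then $y\in U$ and $Hv_0\geq-2\eta I$. On $\overline{B}_1$ we have $v_0\leq2g_k-\eta|z-y|^2$, with equality at $y$. On $\overline{U}$ we have $g_k=p_k\leq f_k$, and so
\[
f_k-v_0\geq-p_k+\eta|z-y|^2\quad\text{on }\overline{U}.
\]
At a point of $\p U$, either $p_k=-\e$ or $|z|=1$. In the first case the right hand side is at least $\e$. In the second it is at least $-\e/10+\eta/4\geq\e$. At $y$, however,
\[
(f_k-v_0)(y)=f_k(y)-2p_k(y)\leq3\e/10.
\]
Let $v$ be a mollification of $v_0$ with $|v-v_0|\leq\e/10$ on $\overline{B}_1$. Then \eqref{gap} holds with $\gamma=\e/2$.
\end{proof}

\subsection{Contact sets}
Let $u$ be as in Theorem \ref{criterion}. We call $x\in\Omega$ a {\it good point} if it has the following three properties.
\begin{itemize}
\item $u$ has a Taylor polynomial $Q$ at $x$.
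\item One of the minorants $P$ of $u$ is defined near $x$, has the same Taylor polynomial $Q$ at $x$, and satisfies $|HP-HQ\,dV|(B_r(x))=o(r^{2n})$.
\item The same holds for one of the minorants of $-u$, with $-Q$ in place of $Q$.
\end{itemize}

Almost every point is good. Indeed, Theorem \ref{taylor} applies to $u$ and to each $P$, and the two Taylor polynomials agree at every density point of $\{P=u\}$ where both exist. The measure $HP$ is locally finite, because it is bounded from below. So at almost every point it has a Lebesgue density $A_0$, in the sense that $|HP-A_0\,dV|(B_r(x))=o(r^{2n})$. Comparing the limits of the rescaled Hessians as distributions shows that $A_0=HQ$.

Let $T^-$ (resp. $T^+$) be the set of points where some $C^2$ function touches $u$ from below (resp. above). These are Borel sets. The proof of the next proposition uses the Alexandrov-Bakelman-Pucci method as B\l ocki \cite{Blo05} and Sz\'ekelyhidi \cite{Sze18} use it for $C^0$ estimates.

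\begin{prop}\label{contact}
At every good point $x$ we have $\Theta_x(HQ)=c$. The sets $T^-$ and $T^+$ have full measure in $\Omega$.
\end{prop}
\begin{proof}
We may assume that the good point is the origin. Put $A_0:=HQ$. For a function $h$, write $h^{(r)}(z):=r^{-2}h(rz)$. Along any sequence $r\to0$, the functions
\[
f_r:=(u-Q)^{(r)},\qquad p_r:=(P-Q)^{(r)}
\]
satisfy the hypotheses of Lemma \ref{touch}. Fix $\eta>0$, and let $\gamma$, $U$ and $v$ be given by that lemma. By \eqref{freeze}, for small $r$ we have in the viscosity sense
\begin{equation}\label{frozen}
\Theta_0(Hu^{(r)})\leq c+\eta\quad\text{on }B_2.
\end{equation}

By \eqref{gap}, the function $Q^{(r)}+v$ touches $u^{(r)}$ from below at some point of $U$. Hence $\Theta_0(A_0-2\eta I)\leq c+\eta$. Letting $\eta\to0$ gives $\Theta_0(A_0)\leq c$. The same argument applied to $-u$ gives the opposite inequality. So $\Theta_0(A_0)=c$.

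Next, if $\eta$ is small enough, there is a constant $K$ such that
\begin{equation}\label{bounded}
A\geq A_0-2\eta I,\quad\Theta_0(A)\leq c+\eta\quad\Longrightarrow\quad\tr A\leq K.
\end{equation}
To see this, take eigenvalues with respect to $\a(0)$. We have $\lambda_i(A)\geq\lambda_i(A_0)-O(\eta)$ for all $i$. Since $\Theta_0(A_0)=c$, it follows that $\arctan\lambda_1(A)\leq\arctan\lambda_1(A_0)+O(\eta)<\hpi$. We fix such an $\eta$.

Put $\psi:=f_r-v$ and $\psi_\e:=(u^{(r)})_\e-Q^{(r)}-v$. Then $\psi_\e$ is semiconcave, and it converges to $\psi$ uniformly on $\overline{U}$. Let $T_\e$ be the set of points where $\psi_\e-\ell$ attains its minimum over $\overline{U}$, for some linear function $\ell$ with $|\nabla\ell|\leq\gamma/8$. For small $\e$, \eqref{gap} shows that $T_\e$ is a compact subset of $U$. On $T_\e$ the map $\nabla\psi_\e$ is Lipschitz, and its image is the closed ball of radius $\gamma/8$.

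At almost every point of $T_\e$, the function $\psi_\e$ is twice differentiable and $D^2\psi_\e\geq0$. At such a point
\[
A:=H(u^{(r)})_\e=H\psi_\e+A_0+Hv\geq A_0-2\eta I.
\]
The inequality \eqref{frozen} passes to inf-convolutions, so \eqref{bounded} applies to $A$. Hence
\[
\tfrac14\Delta\psi_\e=\tr H\psi_\e\leq K-\tr A_0+2n\eta.
\]
As $D^2\psi_\e\geq0$, this bounds the real Jacobian $\det D^2\psi_\e$. By the area formula, $|T_\e|\geq\kappa$ for some $\kappa>0$ independent of $\e$ and $r$.

The set $T:=\bigcap_j\bigcup_{i\geq j}T_{1/i}$ also has measure at least $\kappa$. Each of its points minimizes $\psi-\ell$ over $\overline{U}$ for some linear $\ell$ with $|\nabla\ell|\leq\gamma/8$, and it lies in $U$ by \eqref{gap}. Thus $rT\subset T^-\cap B_r$. We conclude that $T^-$ has positive upper density at every good point. By the Lebesgue density theorem, $T^-$ has full measure. Replacing $u$ by $-u$ gives the same for $T^+$.
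\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
For an integer $M$, let $S_M$ be the set of points $y$ for which there is an affine function $\ell_y$ with $|u-\ell_y|\leq M|\cdot-y|^2$ on $B_{1/M}(y)$. These sets cover $T^-\cap T^+$. So by Proposition \ref{contact}, almost every point is both a good point and a density point of some $S_M$. It suffices to show that $u$ is smooth near such a point, which we take to be the origin.

We first show that $f_r=(u-Q)^{(r)}\to0$ uniformly on $B_1$. Fix $s\in(0,1)$. For small $r$, every $z\in B_1$ lies in a ball $B_s(y)$ with $ry\in S_M$. On this ball, $f_r$ differs from an affine function $\ell$ by at most $M's^2$, where $M':=M+|D^2Q|$. The supremum of $|\ell|$ on a ball is bounded by a dimensional multiple of its mean. Therefore
\[
|f_r(z)|\leq C_nM's^2+C_ns^{-2n}\|f_r\|_{L^1(B_2)}.
\]
Let $r\to0$ and then $s\to0$.

Let $Q_2$ be the homogeneous quadratic part of $Q$. We have $\Theta_0(HQ_2)=c$, and the linearized operator at $Q_2$ is uniformly elliptic with constant coefficients. By the implicit function theorem, for small $r$ there is a solution $U_r$ of
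\[
\Theta_{rz}(HU_r)=c\ \text{ in }B_1,\qquad U_r=Q_2\ \text{ on }\p B_1,
\]
and $U_r\to Q_2$ in $C^{2,1/2}(\overline{B}_1)$. By the Schauder estimates, $U_r$ is bounded in $C^4(B_{1/2})$. The function $w:=f_r+Q_2-U_r$ tends to zero uniformly, and it is a viscosity solution of
\[
\Theta_{rz}(HU_r+Hw)-c=0\quad\text{in }B_{1/2}.
\]
This equation satisfies the hypotheses of Theorem \ref{savin} with a constant independent of $r$. So $u$ is $C^{2,\beta}$ near the origin, and it is smooth there by the Schauder estimates.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem \ref{main}]
(1) For $|c|<\hpi$ this is contained in Theorem \ref{mass}. By symmetry we may therefore assume $c\geq\hpi$. If $\Theta_x(A)\geq\hpi$, the eigenvalues of $A$ with respect to $\a(x)$ satisfy $\arctan\lambda_2+\arctan\lambda_3>0$. So $\lambda_2\geq|\lambda_3|$, and $|A|_\a\leq\sqrt3\,\tr_\a A$.

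Choose coordinates in which $\a$ is Euclidean at a given point. Near that point, we then have $|A|\leq2\tr A$ in the Euclidean metric. So for every constant Hermitian matrix $E$ with $|E|\leq1$, the function $u$ is a viscosity subsolution of the linear elliptic equation $2\tr Hu-\tr(E\,Hu)=0$. Hence it is also a subsolution in the sense of distributions. It follows that $Hu$ is a measure.

(2) We check that $u$ has enough minorants locally, for every $c$. If $c>\hpi$, then $\Theta_x(A)\geq c$ implies $\lambda_3\geq\tan(c-\pi)$. So $u+C|z|^2$ is psh for some $C$, and Proposition \ref{enough} (a) applies.

If $c\leq\hpi$, suppose that $\Theta_x(A)\leq c$ and $\lambda_3\geq-C$ with $C\geq1$. Then $2\arctan\lambda_2\leq\hpi+\arctan C$, that is,
\[
\lambda_2\leq C+\sqrt{1+C^2}\leq3C.
\]
Since $\a$ is comparable to the Euclidean metric, Proposition \ref{enough} (c) applies.

The same reasoning applies to $-u$, which has phase $-c$. So (2) follows from (1) and Theorem \ref{criterion}.

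(3) By Theorem \ref{mass} with $c_0=|c|$, the measure $\mu_\phi$ is positive, and its total mass is $\Re\, Z$. On $X\setminus\Sigma$ it equals $(\cos c)\,v_\phi\a^3$. This gives $\Re\, Z>0$ and the second inequality. The first is the integral of \eqref{massineq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alldim}]
Suppose that $\phi$ has locally finite volume. Since $|\chi_\psi|_\a\leq\sqrt{n}\,v_\psi$ for smooth $\psi$, the Hessian $Hu$ is a measure. The volume densities for $\a$ and for the Euclidean metric are comparable, so Proposition \ref{enough} (d) applies to both $u$ and $-u$.

Suppose instead that $\chi_\phi\geq-C\a$. Then $Hu$ is again a measure, and Proposition \ref{enough} (a) and (b) apply to $u$ and $-u$ respectively. The case $\chi_\phi\leq C\a$ is symmetric. In each case Theorem \ref{criterion} completes the proof.
\end{proof}

\end{document}
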